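\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Fi}{F_\infty}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Gal}{Gal}
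\DeclareMathOperator{\Har}{Har}

\title[Galois representations of Drinfeld modular forms]{On the Galois representations attached to Drinfeld modular forms of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hecke eigenvalues of a Drinfeld modular eigenform of any rank $r$, over any global function field, are the values of $r$ algebraic Hecke characters, and we attach to the form $r$ compatible systems of Galois characters (this extends theorems of B\"ockle for $r=2$). To do so, we show that a cusp form is determined by its polynomial moments, in the manner of Amice--V\'elu, Vishik and De Ieso, and that the Hecke operators of index $\alpha$ act on these moments by polynomial functions of $\alpha$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a global function field of characteristic $p$, and let $A$ be the ring of its elements that are regular away from a fixed place $\infty$. Drinfeld modular forms of rank two were introduced by Goss \cite{Go}. Their Hecke operators are completely multiplicative, which suggests that an eigenform should have a Galois representation of dimension one. B\"ockle proved this for cusp forms. Starting from Teitelbaum's description of these forms by harmonic cocycles \cite{Te}, he constructed an Eichler--Shimura isomorphism with the cohomology of a crystal on the modular curve \cite{Bo1}. He later deduced that the eigenvalues are the values of an algebraic Hecke character \cite{Bo2}.

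In rank $r\geq 3$ much less is known. The foundations have been laid by Pink \cite{Pi} and by Basson, Breuer and Pink \cite{BBP}: the spaces of modular forms are finite-dimensional, and there are $r$ Hecke operators at each good prime. Steps towards a higher rank version of the work of Teitelbaum and B\"ockle have been taken by Gr\"af, who studies a residue map for $\GL_3$ \cite{Gr}, and by B\"ockle and Chinthalagiri Venkata, who study the unstable part of the building \cite{BC}. As far as we know, the problem of attaching Galois representations to a general eigenform has remained open in every rank $r\geq 3$.

This article solves that problem in all ranks and for all $r$ Hecke operators. The starting point is the mechanism behind De Ieso's description of universal unitary completions for $\GL_2$ of a $p$-adic field \cite{DI}, which builds on \cite{AV,Vi,BB}. There, an invariant norm imposes a growth condition on a distribution at every scale, and a distribution with this growth is determined by its moments of bounded degree. We prove a statement of the same kind on Drinfeld's period domain, and use it to replace a cusp form by a finite amount of algebraic data.

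The second ingredient takes the place of the Eichler--Shimura isomorphism. It is an elementary observation on pairs of matrices with $M'M=\alpha$: once some rows of $M$ and the complementary columns of $M'$ are fixed, this equation is \emph{linear} in $\alpha$ and in the remaining entries. With the Riemann--Roch theorem, this shows that the Hecke operators depend polynomially on $\alpha$. No crystal is used, so for $r=2$ we obtain a different proof of the existence of B\"ockle's characters. We do not realize the characters in the cohomology of the modular variety.

\subsection{Notation}
Let $\Fi$ be the completion of $F$ at $\infty$, with ring of integers $\OO$, uniformizer $\pi$, valuation $v_\infty$ and residue field $\Fq$. Let $\Ci$ be the completion of an algebraic closure of $\Fi$, with $|\pi|=q^{-1}$, and let $\overline F$ be the algebraic closure of $F$ in $\Ci$. We write $\widehat A$ for the profinite completion of $A$ and put $\Af=\widehat A\otimes_AF$.

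We fix a non-zero proper ideal $\n$ of $A$, and let $K\subset\GL_r(\widehat A)$ be the principal congruence subgroup of level $\n$. Every compact open subgroup of $\GL_r(\Af)$ contains such a $K$. Unless otherwise stated, $r\geq2$.

Let $\Omega$ be the set of column vectors $z\in\Ci^r$ whose entries are linearly independent over $\Fi$. Let $\HH_k$ be the space of functions on $\Omega$ that are homogeneous of degree $-k$ and holomorphic on the period domain $\{z\in\Omega: z_r=1\}$. We write $(f\circ\gamma)(z)=f(\gamma z)$. A row vector $\ell\in\Fi^r$ is regarded as the linear form $z\mapsto\ell z$, so that elements of $\Sym^m\Fi^r$ are polynomials in $z$. For an $\OO$-lattice $\Lambda\subset\Fi^r$ with basis $y=(y_1,\dots,y_r)$, and $f\in\HH_k$, put
\[
\vol(\Lambda)=|\det y|,\qquad
|f|_\Lambda=\sup\{|f(z)| : |\ell z|=1\text{ for all }\ell\in\Lambda\setminus\pi\Lambda\}.
\]
The weight $k$ is an integer $\geq1$, and $m=k-r$.

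\subsection{Statement of the results}
Let $\mathcal M_k$ be the space of modular forms of rank $r$, weight $k$ and level $K$, and let $\mathcal S_k$ be the subspace of cusp forms. Their elements are functions $f(z,g)$ on $\Omega\times\GL_r(\Af)$; the definitions are recalled in \S\ref{review}. For a prime $v\nmid\n$ of $A$ with uniformizer $\varpi_v$, and for $1\leq i\leq r$, put
\[
(T_{v,i}f)(z,g)=\sum_{h\in K\delta_{v,i}K/K}f(z,gh),\qquad
\delta_{v,i}=\mathrm{diag}(\underbrace{\varpi_v,\dots,\varpi_v}_{i},1,\dots,1).
\]
These operators commute. For $\alpha\in1+\n$ put $T_{\alpha,i}=\prod_vT_{v,i}^{v(\alpha)}$.

The first ingredient is local. If $k\geq r$, a form $f\in\HH_k$ has \emph{moments}
\[
c_f(\sigma)(P)=\Res_\sigma(Pf\,dz),\qquad dz=dz_1\wedge\dots\wedge dz_r,
\]
where $P$ is a homogeneous polynomial of degree $m$ and $\sigma=(\Lambda_s)_{s\in\Z}$ is a complete chain of lattices (\S\ref{cocycles}, \S\ref{residues}).

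\begin{theo}\label{moments}
Let $f\in\HH_k$ be such that $\|f\|=\sup_\Lambda|f|_\Lambda\vol(\Lambda)^{-k/r}$ is finite. If $k<r$, then $f=0$. If $k\geq r$, then
\[
\|f\|=\sup_{\sigma}\ \sup_{P\in\Sym^m\Lambda_0}|c_f(\sigma)(P)|\vol(\Lambda_0)^{-m/r}.
\]
In particular $f$ is determined by $c_f$.
\end{theo}

Cusp forms satisfy this growth condition (Proposition \ref{growth}), so the Hecke operators can be studied on the moments. Call a map from $1+\n$ to an abelian group \emph{polynomial} if, for some $D$, all its $(D+1)$-fold additive differences with increments in $\n$ vanish.

\begin{theo}\label{poly}
For $1\leq i\leq r$, the map $\alpha\mapsto T_{\alpha,i}$ from $1+\n$ to $\End(\mathcal S_k)$ is polynomial.
\end{theo}

This map is also multiplicative, and the two properties together are very restrictive. They lead to our main result.

\begin{theo}\label{main}
Let $1\leq i\leq r$, and let $f\in\mathcal M_k$ be non-zero with $T_{v,i}f=a_{v,i}f$ for all $v\nmid\n$. Then there is a finite extension $E\subset\overline F$ of $F$, in which $A$ has integral closure $A_E$, such that all $a_{v,i}$ lie in $A_E$ and the following hold.
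\begin{enumerate}
\item[(i)] There are ring homomorphisms $\theta_1,\dots,\theta_d\colon A\to A_E$ such that
\begin{equation}\label{hecke}
\prod_v a_{v,i}^{v(\alpha)}=\theta_1(\alpha)\cdots\theta_d(\alpha)\qquad\text{for all }\alpha\in1+\n.
\end{equation}
The eigenvalue $a_{v,i}$ is zero if and only if $v$ is the kernel of some $\theta_j$.
\item[(ii)] Let $\lambda$ be a maximal ideal of $A_E$. The set $Z_\lambda=\{v\nmid\n: a_{v,i}\in\lambda\}$ has at most $d$ elements. There is a unique continuous character
\[
\chi_{f,i,\lambda}\colon\Gal(F^{\mathrm{sep}}/F)\longrightarrow E_\lambda^\times
\]
which, at every prime $v\nmid\n$ outside $Z_\lambda$, is unramified and satisfies $\chi_{f,i,\lambda}(\mathrm{Frob}_v)=a_{v,i}$. It is trivial on the decomposition groups at $\infty$.
\end{enumerate}
\end{theo}

By \eqref{hecke}, the map $v\mapsto a_{v,i}$ is, outside finitely many primes, an algebraic Hecke character. Its infinity type is the sum of the injective $\theta_j$. As in rank two \cite{Bo2}, these embeddings are not required to be the given inclusion of $A$. A simultaneous eigenform of all the $T_{v,i}$ thus has $r$ Hecke characters and $r$ compatible systems of Galois characters.

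Since $\mathcal M_k$ is finite-dimensional, it carries finitely many systems of eigenvalues. Part (i) therefore has the following consequence.

\begin{coro}
For all but finitely many $v$, the operators $T_{v,1},\dots,T_{v,r}$ are invertible on $\mathcal M_k$.
\end{coro}

\subsection{Plan of the article}
Section 2 collects what we need on modular forms and on polynomial maps. Section 3 introduces the moments and proves Theorem \ref{moments}. Section 4 shows that this theorem applies to cusp forms, and that their moments are traces of finitely supported functions. Section 5 contains the lattice point count on which the argument turns. In Section 6 we prove Theorems \ref{poly} and \ref{main}, and we close with an example.

\section{Preliminaries}

\subsection{Review of Drinfeld modular forms}\label{review}
A \emph{weak modular form} of weight $k$ and level $K$ is a function $f\colon\Omega\times\GL_r(\Af)\to\Ci$ such that each $f_g=f(\cdot,g)$ lies in $\HH_k$ and
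\[
f(\gamma z,\gamma g\kappa)=f(z,g)\qquad(\gamma\in\GL_r(F),\ \kappa\in K).
\]
Put $L_g=F^r\cap\widehat A^rg^{-1}$ and $\Gamma_g=\GL_r(F)\cap gKg^{-1}$. Then $\Gamma_g$ is the group of automorphisms of $L_g$ congruent to $1$ modulo $\n$, and it fixes $f_g$. It lies in $\SL_r(F)$. Its finite subgroups are $p$-groups, because it embeds in a pro-$p$ group at a prime dividing $\n$.

Write $z=(z_1,z')$. We say that $z_1\to\infty$ if $z'$ is fixed and the distance from $z_1$ to $\Fi^{r-1}z'$ tends to infinity. We use the following results.
\begin{enumerate}
\item[(a)] \cite[Part I, \S\S4--6]{BBP} Near infinity, $f_g$ is a Laurent series in a parameter $u$, with coefficients holomorphic in $z'$, and $u\to0$ exactly when $z_1\to\infty$. The form $f$ is \emph{modular} if for all $g$ this series has order $\geq0$. It is a \emph{cusp form} if for all $g$ it has order $\geq1$. For fixed $g$, the orders of all $f_g\circ\delta$, $\delta\in\GL_r(F)$, are accounted for by a finite set of $\delta$ depending only on $\Gamma_g$.
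\item[(b)] \cite[Part II, \S\S7--11]{BBP}, \cite{Pi} The modular forms of weight $k$ for $\Gamma_g$ are the sections of $\mathcal L^k$, for a line bundle $\mathcal L$ on the Satake compactification, which is projective. The Drinfeld modules of the lattices $L_gz$ extend to a generalized Drinfeld module $\varphi$ on it. In particular, for non-constant $a\in A$, the coefficients of $\varphi_a$ other than the linear one are modular forms without common zero on the compactification.
\end{enumerate}

For $\alpha\in1+\n$ and fixed $g$ and $i$, put
\[
\Delta_\alpha=\{M\in1+\n\End_A(L_g):\ \det M=\alpha^i,\ \alpha M^{-1}\in\End_A(L_g)\}.
\]
For $M\in\Delta_\alpha$, the matrix $\alpha M^{-1}$ also lies in $1+\n\End_A(L_g)$.

\begin{lemm}\label{formula}
For a weak modular form $f$ we have $(T_{\alpha,i}f)_g=\sum_{M\in\Delta_\alpha/\Gamma_g}f_g\circ M^{-1}$.
\end{lemm}

\begin{proof}
Fix $v\nmid\n$. Let $D_e$ be the Hecke operator at $v$ that sums over the lattices $L'\supset L$ such that $L'/L$ is killed by $v^e$ and has length $ie$. Thus $D_1=T_{v,i}$. We claim that $D_1D_e\equiv D_{e+1}\pmod p$; this is a case of the mod $p$ Satake isomorphism \cite{He}, and we check it directly.

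Only quotients $Q=L'/L$ killed by $v^{e+1}$ and of length $i(e+1)$ occur in $D_1D_e$. The multiplicity of such a $Q$ is the number of subspaces of dimension $i$ between $v^eQ$ and $Q[v]$. The dimensions of $v^jQ/v^{j+1}Q$, for $0\leq j\leq e$, are non-increasing with average $i$. Hence $\dim v^eQ\leq i\leq\dim Q[v]$. The multiplicity is therefore a non-zero Gaussian binomial coefficient, which is $1$ modulo $p$.

It follows that $T_{\alpha,i}f$ is the sum of the $f(z,gh)$ over the cosets $hK$ such that $h$ and $\alpha h^{-1}$ are integral, $h\equiv1\bmod\n$ and $\det h\in\alpha^i\widehat A^\times$. Each coset has a representative of determinant $\alpha^i$. By strong approximation for $\SL_r$, it has one of the form $g^{-1}Mg$ with $M\in\Delta_\alpha$, and $M\Gamma_g$ is unique. Finally $f(z,Mg)=f(M^{-1}z,g)$.
\end{proof}

For $i=r$ we have $\Delta_\alpha=\alpha\Gamma_g$, so that
\begin{equation}\label{central}
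T_{\alpha,r}=\alpha^k.
\end{equation}
This also holds in rank one, where there is no condition at infinity.

\subsection{Polynomial maps}
A $\Ci$-valued function on a finite affine space over $\Fp$ has \emph{degree $\leq D$} if it is a polynomial of degree $\leq D$ in affine coordinates. Its $(D+1)$-fold differences then vanish.

\begin{lemm}\label{push}
Let $\phi\colon S\to H$ be an affine map of finite affine spaces over $\Fp$, and let $Q\colon S\to\Ci$ have degree $\leq m$. Then $h\mapsto\sum_{\phi(s)=h}Q(s)$ has degree $\leq m+(p-1)(\dim H-\dim S)$.
\end{lemm}

\begin{proof}
Summing over one coordinate lowers the degree by at least $p-1$, since $\sum_{x\in\Fp}x^n=0$ for $0\leq n<p-1$. Extending by zero from a hyperplane $x=0$ amounts to multiplying by $1-x^{p-1}$. The map $\phi$ is a composite of such projections and inclusions.
\end{proof}

The next lemma is a variant of known descriptions of multiplicative polynomial maps on a ring; compare \cite{DTV}.

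\begin{lemm}\label{mult}
Let $R$ be an algebraically closed field of characteristic $p$. Let $\psi\colon1+\n\to R$ be polynomial and multiplicative, with $\psi(1)=1$. Then there are ring homomorphisms $\theta_1,\dots,\theta_d\colon A\to R$ such that $\psi(\alpha)=\prod_j\theta_j(\alpha)$ for all $\alpha\in1+\n$.
\end{lemm}

\begin{proof}
Let $d$ be minimal such that the $(d+1)$-fold differences of $\psi$ vanish. If $d=0$, then $\psi=1$. Otherwise
\[
B(h_1,\dots,h_d)=\sum_{J\subset\{1,\dots,d\}}(-1)^{d-|J|}\,\psi\Big(\beta+\sum_{j\in J}h_j\Big)\qquad(h_j\in\n)
\]
is independent of $\beta\in1+\n$, additive in each $h_j$, and not identically zero. Multiplying by $\psi(\alpha)$ gives
\[
\psi(\alpha)B(h_1,\dots,h_d)=B(\alpha h_1,\dots,\alpha h_d).
\]
Take tensor products over $\Fp$. Then $B$ is a non-zero $R$-linear form on $N=R\otimes\n^{\otimes d}$, which is a module over the finitely generated $R$-algebra $R\otimes A^{\otimes d}$. Let $\mathfrak J$ be the ideal generated by the elements $\alpha^{\otimes d}-\psi(\alpha)$. The form $B$ kills $\mathfrak JN$, so $\mathfrak J$ is a proper ideal. By the Nullstellensatz, some $R$-algebra homomorphism $R\otimes A^{\otimes d}\to R$ kills $\mathfrak J$. Its restrictions to the $d$ factors are the $\theta_j$.
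\end{proof}

\section{Moments of holomorphic forms}

\subsection{Harmonic cocycles}\label{cocycles}
A \emph{chain} is a sequence $\sigma=(\Lambda_s)_{s\in\Z}$ of lattices in $\Fi^r$ such that $\Lambda_{s+1}\subset\Lambda_s$ has colength one and $\Lambda_{s+r}=\pi\Lambda_s$. The group $\GL_r(\Fi)$ acts on chains on the right. A function $c$ from chains to an abelian group is a \emph{harmonic cocycle} if:
\begin{itemize}
\item shifting the indices by one multiplies $c$ by $(-1)^{r-1}$;
\item the sum of $c$ over the $q+1$ chains that agree with a given chain outside one residue class of indices modulo $r$ is zero.
\end{itemize}
Such a $c$ is invariant under homotheties.

A basis $e_0,\dots,e_{r-1}$, extended by $e_{s+r}=\pi e_s$, is \emph{adapted} to $\sigma$ if each $\Lambda_s$ is spanned by the $e_t$ with $t\geq s$. Fix one, and let $I$ be the stabilizer of $\sigma$, an Iwahori subgroup. Consider a bijection $w$ of $\Z$ with $w(t+r)=w(t)+r$. Let $\sigma^w$ be the chain with adapted basis $(e_{w(t)})$, and let $\sgn w$ be the sign of the permutation induced on $\Z/r\Z$. By the Iwahori--Bruhat decomposition, the $\sigma^w$ represent the $I$-orbits of chains. For harmonic $c$ we have
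\begin{equation}\label{orbit}
\sum_{\sigma'\in\sigma^wI}c(\sigma')=\sgn(w)\,c(\sigma).
\end{equation}
Indeed, the elements $w$ of length zero are the shifts, and for them this is the first axiom. When a simple reflection increases the length of $w$, each chain of the orbit is replaced by the $q$ other chains through one of its panels. By the second axiom, this changes the sign of the sum.

The chains in the next lemma are those in permissible relative position, in the sense of Kottwitz and Rapoport \cite{KR}. The lemma will let us treat Hecke operators of different degrees at the same time.

\begin{lemm}\label{permissible}
Let $j\geq0$ and $0\leq n\leq jr$. For harmonic $c$ we have $c(\sigma)=\sum c(\sigma')$, where $\sigma'=(\Lambda'_s)$ runs through the chains such that $\pi^j\Lambda_s\subset\Lambda'_s\subset\Lambda_s$ and $\Lambda_s/\Lambda'_s$ has length $n$ for all $s$.
\end{lemm}

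\begin{proof}
These conditions are $I$-invariant. For $\sigma'=\sigma^w$ they say that $t\leq w(t)\leq t+jr$ for all $t$, and that $n(w)=\sum_{t=0}^{r-1}\lfloor w(t)/r\rfloor$ equals $n$. By \eqref{orbit}, we must show that the signs of these $w$ add up to $1$.

Consider the free $\Z[x]$-module with basis $b_0,\dots,b_{r-1}$. Put $b_{t+r}=xb_t$ and $\Pi b_t=b_{t+1}$. Then $\Pi^r=x$ and $\det(1-y\Pi)=1-y^rx$. Expanding $\bigwedge_{t=0}^{r-1}(b_t+\dots+b_{t+jr})$ gives
\[
\sum_{w:\ t\leq w(t)\leq t+jr}\sgn(w)\,x^{n(w)}=\det(1+\Pi+\dots+\Pi^{jr})=\frac{\det(1-x^j\Pi)}{\det(1-\Pi)}=\frac{1-x^{jr+1}}{1-x}.
\]
The coefficient of $x^n$ is $1$.
\end{proof}

\subsection{Residues}\label{residues}
Over $p$-adic fields, the following construction is due to Schneider--Teitelbaum \cite{ST} and de Shalit \cite{dS}. We include the proofs because we work in characteristic $p$.

Let $y_1,\dots,y_r$ be a basis adapted to $\sigma$, so that $y_j=e_{j-1}$. The region $|y_1|>\dots>|y_r|>|\pi y_1|$ lies in $\Omega$. For $h\in\HH_r$ we have there a Laurent expansion
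\[
h\,dz=\sum_{\beta\in\Z^r}b_\beta\,y^\beta\,\frac{dy}{y},\qquad\frac{dy}y=\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_r}{y_r},
\]
and we put $\Res_\sigma(h\,dz)=b_0$.

Let $\mathcal R$ be the ring of rational functions in $z$ over $\Ci$ whose denominator is a product of forms $\ell\in\Fi^r\setminus\{0\}$. The period domain is exhausted by affinoids whose algebras are topologically generated by ratios of such forms \cite[\S1]{SS}. Hence $\mathcal R\cap\HH_k$ is dense in $\HH_k$ for uniform convergence on affinoids. Both $\Res_\sigma$ and $|\cdot|_\Lambda$ are continuous for this topology. On $\mathcal R$, the norm $|\cdot|_\Lambda$ is the Gauss norm with respect to a basis of $\Lambda$.

Let $\ell=(\ell_1,\dots,\ell_r)$ be a basis of $\Fi^r$. Define $w(j)\in\{1,\dots,r\}$ by requiring that $\ell_j\in\Lambda_s\setminus\Lambda_{s+1}$ with $s\equiv w(j)-1\bmod r$. Put $\epsilon_\ell(\sigma)=\sgn w$ if $w$ is a permutation, and $\epsilon_\ell(\sigma)=0$ otherwise.

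\begin{lemm}\label{res}
\begin{enumerate}
\item[(i)] For $\beta\in\Z^r$ with sum zero, $\Res_\sigma(\ell^\beta\,d\ell/\ell)$ is $\epsilon_\ell(\sigma)$ if $\beta=0$, and is $0$ otherwise.
\item[(ii)] The residue $\Res_\sigma(h\,dz)$ does not depend on the adapted basis, and is a harmonic cocycle in $\sigma$. For $\gamma\in\GL_r(\Fi)$ it equals $\det(\gamma)\Res_{\sigma\gamma}((h\circ\gamma)\,dz)$.
\item[(iii)] We have $|\Res_\sigma(h\,dz)|\leq|h|_{\Lambda_0}/\vol(\Lambda_0)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) On the region above, $\ell_j$ is a constant times $y_{w(j)}(1+\eta_j)$, where $\eta_j=\sum_{l\neq w(j)}t_{jl}\,y_l/y_{w(j)}$ and each term has absolute value $<1$. So it suffices to prove the identity in $\Z[y^{\pm1}][[t_{jl}]]$, and we may do this after passing to rational coefficients. There, exact forms have residue zero. The form $\ell^\beta d\ell/\ell$ is exact if $\beta\neq0$. For $\beta=0$ it differs from $\bigwedge_jdy_{w(j)}/y_{w(j)}$ by an exact form, because the $d\log(1+\eta_j)$ are exact.

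(ii) The ring $\mathcal R$ is spanned by the Laurent monomials in bases. To see this, suppose that the forms in a denominator satisfy a relation $\ell_0=\sum c_j\ell_j$. Multiply repeatedly by $1=\sum c_j\ell_j/\ell_0$, until one of the $\ell_j$ has disappeared from each term. By induction we reach independent denominators, which we complete to a basis.

By density and (i), the first two assertions need only be checked for $\epsilon_\ell$. This function does not involve $y$. It is the fundamental cycle of the apartment of $\ell$, so it is harmonic. The last assertion holds because $y\gamma$ is adapted to $\sigma\gamma$.

(iii) For $h\in\mathcal R$, apply Cauchy's inequality and let the radii $|y_j|$ tend to $1$. The general case follows by density.
\end{proof}

\subsection{Forms of bounded growth}
Let $\overline{\mathcal R}$ be the ring obtained from $\overline{\mathbb F}_q[y_1,\dots,y_r]$ by inverting the non-zero $\Fq$-linear forms. Call $\phi\in\overline{\mathcal R}$ \emph{decaying} if $\phi(y+te)$ has negative degree in $t$ for every non-zero $e\in\Fq^r$; we include $\phi=0$. Call a basis $\ell$ \emph{unitriangular} if each $\ell_j-y_j$ is a linear combination of $y_1,\dots,y_{j-1}$. The next lemma is close to the decompositions of \cite{BV} and \cite{PS}.

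\begin{lemm}\label{decay}
A decaying function is a linear combination of fractions $\ell_1^{-a_1}\cdots\ell_r^{-a_r}$, with $\ell$ unitriangular over $\Fq$ and all $a_j\geq1$.
\end{lemm}

\begin{proof}
These fractions are decaying. We use induction on $r$, the case $r=0$ being trivial, and then on the total order of the poles of $\phi$ along the forms that involve $y_r$. If there is no such pole, then $\phi$ is a polynomial in $y_r$ of negative degree, so $\phi=0$.

Otherwise, let $\ell_r=y_r+\cdots$ be such a pole, of order $a$. Let $\phi_1(y_1,\dots,y_{r-1})$ be the restriction of $\ell_r^a\phi$ to the hyperplane $\ell_r=0$. Take a direction $e$ in this hyperplane. Restriction preserves the degree along $e$ of each linear form in the denominator, and does not increase that of the numerator. So $\phi_1$ is decaying, and by induction $\phi_1/\ell_r^a$ has the required shape. Subtracting it from $\phi$ lowers the total order.
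\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
For $k\geq r$, the inequality $\geq$ follows from Lemma \ref{res}(iii). Suppose that $f\neq0$. Then $\|f\|>0$, because the period domain is smooth and connected. Let $\Lambda$ be any lattice such that
\[
|f|_\Lambda\vol(\Lambda)^{-k/r}>q^{-k/r}\|f\|.
\]
It suffices to show that $k\geq r$, and that $|c_f(\sigma)(P)|=|f|_\Lambda/\vol(\Lambda)$ for some $\sigma$ with $\Lambda_0=\Lambda$ and some $P\in\Sym^m\Lambda$.

By the choice of $\Lambda$, each of the finitely many sublattices $\Lambda'\subset\Lambda$ of colength one satisfies $|f|_{\Lambda'}<|f|_\Lambda$. We use nothing else about $f$. By density and Lemma \ref{res}(iii), we may therefore suppose that $f\in\mathcal R$ and $|f|_\Lambda=1$. Write $f=N/\prod\ell$, with $|N|_\Lambda=1$ and each $\ell\in\Lambda\setminus\pi\Lambda$. A basis $y$ of $\Lambda$ gives a non-zero reduction $\bar f\in\overline{\mathcal R}$.

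Let $\Lambda'$ be spanned by $\pi y_1,y_2,\dots,y_r$. Then $|N|_{\Lambda'}\geq q^{\deg_{y_1}\bar N}$ and $|\ell|_{\Lambda'}=q^{\deg_{y_1}\bar\ell}$. Since $|f|_{\Lambda'}<1$, we get $\deg_{y_1}\bar f<0$. This holds for every basis $y$, so $\bar f$ is decaying. Lemma \ref{decay} now shows that $k\geq r$. Choose one unitriangular lift to $\Lambda$ of each unitriangular basis over $\Fq$. The same lemma gives
\[
f=\sum_{\ell,\beta}b_{\ell,\beta}\,\ell_1^{-\beta_1-1}\cdots\ell_r^{-\beta_r-1}+f_1,\qquad|f_1|_\Lambda<1,\qquad\max|b_{\ell,\beta}|=1,
\]
where $\ell$ runs through these lifts and $\beta\in\Z_{\geq0}^r$ has sum $m$.

Choose $(\ell,\beta)$ with $|b_{\ell,\beta}|=1$. Let $P=\ell^\beta$, and let $\sigma$ be the chain with adapted basis $\ell$. For any other lift $\ell'$, the map $w$ that defines $\epsilon_{\ell'}(\sigma)$ satisfies $w(j)\leq j$ for all $j$, with at least one strict inequality. Hence $\epsilon_{\ell'}(\sigma)=0$. By Lemma \ref{res}(i) and (iii), the number $\det(y)\,c_f(\sigma)(P)$ differs from $b_{\ell,\beta}$ by an element of absolute value $<1$. This proves the claim.
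\end{proof}

\section{Passage to cocycles}

In this section we fix $g$ and write $L=L_g$ and $\Gamma=\Gamma_g$. The letter $C$ denotes constants independent of $z$.

\subsection{Growth of modular forms}
For $z\in\Omega$ put $\mu(z)=\min\{|xz|:0\neq x\in L\}$.

\begin{prop}\label{growth}
Let $f\in\HH_k$ be a modular form for $\Gamma$.
\begin{enumerate}
\item[(i)] We have $|f(z)|\leq C\mu(z)^{-k}$.
\item[(ii)] If $f$ is a cusp form, then $\|f\|<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a non-constant $a\in A$. Let $e(X)=X\prod_{0\neq\xi\in Lz}(1-X/\xi)$. The Drinfeld module of $Lz$ satisfies
\[
\varphi_a(X)=aX\prod_{0\neq x\in a^{-1}L/L}\Big(1-\frac X{e(xz)}\Big).
\]
Choose each $x$ in its class so that $|xz|$ is minimal. Then $|1-xz/\xi|\geq\max(1,|xz|/|\xi|)$ for all $\xi$. In particular $|e(xz)|\geq|xz|\geq\mu(z)/|a|$. So a coefficient of $\varphi_a$ of weight $w$ is bounded by $C\mu(z)^{-w}$.

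By \S\ref{review}(b), the coefficients of positive weight have no common zero on a projective variety. The graded ring $\bigoplus_{n\geq0}H^0(\mathcal L^n)$ is therefore integral over the subalgebra that they generate. A homogeneous monic equation for $f$ over this subalgebra gives (i).

For (ii), let $\Delta=\pm a\prod_xe(xz)^{-1}$ be the leading coefficient, and let $w$ be its weight. It has no zero on $\Omega$. We claim that $f^n/\Delta$ is a modular form of positive weight for large $n$. By \S\ref{review}(a), only finitely many $u$-expansions need be examined. If $n$ exceeds the order of $\Delta$ in each of them, the polar coefficients of $f^n/\Delta$ vanish wherever the leading coefficient of $\Delta$ does not. They then vanish identically, which proves the claim.

Let $\rho$ be the largest of the numbers $|xz|$, and consider an $x$ attaining it. Let $\xi_0\in Lz$ have absolute value $\mu(z)$. In the product for $e(xz)$, keep only the factors with $\xi=b\xi_0$, for $nk-1$ fixed non-zero elements $b\in A$. This gives $|e(xz)|\geq C^{-1}\rho\,(\rho/\mu(z))^{nk-1}$. Hence $|\Delta(z)|\leq C\mu(z)^{nk-w}\rho^{-nk}$. Applying (i) to $f^n/\Delta$, we obtain $|f(z)|\leq C\rho^{-k}$.

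Finally, let $B=\{x\in\Fi^r:|xz|\leq\rho\}$. Since $a^{-1}L\subset L+B$, induction gives $L[1/a]\subset L+B$. By density, $\Fi^r=L+B$. So $\vol(B)$ is bounded below by the covolume of $L$. If $z$ is as in the definition of $|f|_\Lambda$, then $\vol(B)=\rho^r\vol(\Lambda)$. Therefore $|f(z)|\leq C\vol(\Lambda)^{k/r}$.
\end{proof}

\subsection{Invariant cocycles}
Suppose that $k\geq r$, and put $W=\Hom_F(\Sym^mF^r,\Ci)$. Let $\Har(\Gamma)$ be the space of $W$-valued harmonic cocycles $c$ such that
\[
c(\sigma\gamma)(P\circ\gamma)=c(\sigma)(P)\qquad(\gamma\in\Gamma).
\]
For $\alpha\in1+\n$, define an endomorphism $t_\alpha$ of $\Har(\Gamma)$ by
\[
(t_\alpha c)(\sigma)(P)=\sum_{M\in\Delta_\alpha/\Gamma}c(\sigma M)(P\circ M).
\]
By Lemmas \ref{formula} and \ref{res}(ii), for $f\in\mathcal S_k$ we have $c_{f_g}\in\Har(\Gamma)$ and
\begin{equation}\label{equiv}
c_{(T_{\alpha,i}f)_g}=\alpha^i\,t_\alpha c_{f_g}.
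\end{equation}

Let $\XX$ be the set of chains with $\vol(\Lambda_0)=1$. Every chain is a shift of a unique element of $\XX$, and $\SL_r(\Fi)$ acts transitively on $\XX$. For $r=2$, the finiteness of the support in the next proposition is due to Teitelbaum \cite{Te}.

\begin{prop}\label{trace}
\begin{enumerate}
\item[(i)] For $c\in\Har(\Gamma)$ there is a finitely supported function $c_0\colon\XX\to W$ such that $c(\sigma)(P)=\sum_{\gamma\in\Gamma}c_0(\sigma\gamma)(P\circ\gamma)$ for all $\sigma\in\XX$.
\item[(ii)] The space $\Har(\Gamma)$ is finite-dimensional, and the eigenvalues of $t_\alpha$ are integral over $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma\in\XX$, with stabilizer $I$ in $\GL_r(\Fi)$. The group $\Gamma_\sigma=\Gamma\cap I$ is a finite $p$-group. It therefore lies in the unipotent radical $U$ of a Borel subgroup. Choose a basis adapted to $\sigma$ whose diagonal torus lies in this Borel subgroup; this is possible because a chamber and a chamber at infinity lie in a common apartment. Let $B^-$ be the opposite Borel subgroup, so that $I=(I\cap B^-)(I\cap U)$.

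Let $U_1$ be an open normal subgroup of $I\cap U$ that meets $\Gamma_\sigma$ trivially. Choose a diagonal matrix $t$, with entries in $\pi^{\Z}$, such that
\[
t^{-1}(I\cap U)t\subset U_1,\qquad t^{-1}(I\cap B^-)t\supset I\cap B^-.
\]
Then the orbit $\sigma tI$ equals $\sigma t(I\cap U)$, and the stabilizers in $U$ of its elements lie in $U_1$. So $\Gamma_\sigma$ acts freely on it. By \eqref{orbit}, $c(\sigma)$ is the sum of $c$ over this orbit. Hence $c(\sigma)=N_\sigma w_\sigma$ for some $w_\sigma\in W$, where $N_\sigma$ is the sum of the elements of $\Gamma_\sigma$.

Suppose that $|\Gamma_\sigma|=p^s$. Using a chain of subgroups of successive index $p$, we can write $N_\sigma$ as a product of $s$ elements of the augmentation ideal of $\Fp[\Gamma_\sigma]$. So $N_\sigma W=0$ if $s\geq\dim W$. On the other hand, $\Gamma$ has finite covolume in $\SL_r(\Fi)$ \cite{Ha}, which means that $\sum_{\sigma\in\XX/\Gamma}|\Gamma_\sigma|^{-1}$ converges. Thus only finitely many orbits have $s<\dim W$. Put $c_0(\sigma)=w_\sigma$ for one representative of each of them, and $c_0=0$ elsewhere. This proves (i).

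All elements of $\Har(\Gamma)$ are supported on these finitely many orbits. So $\Har(\Gamma)$ is cut out of a finite power of $W$ by linear equations with coefficients in $F$. Consequently, the $c$ such that $c(\sigma)(\Sym^m_AL)\subset A$ for all $\sigma$ form a finitely generated $A$-module that spans $\Har(\Gamma)$. This module is stable under $t_\alpha$, which proves (ii).
\end{proof}

\section{Lattice points}

Let $1\leq i\leq r-1$. Fix an $A$-lattice $\mathfrak E\subset\Mat_r(F)$ and two $\OO$-lattices $\mathfrak B,\mathfrak B'\subset\Mat_r(\Fi)$. For $N\geq0$ put
\[
H_N=(1+\n)\cap\pi^{-rN}\OO.
\]
This is a finite affine space over $\Fp$, and it does not contain $0$. For $\alpha\in H_N$, let $Y_N(\alpha)$ be the finite set of pairs $(M,M')$ of elements of $1+\mathfrak E$ such that
\[
M'M=\alpha,\qquad\det M=\alpha^i,\qquad\pi^{iN}M\in\mathfrak B,\qquad\pi^{(r-i)N}M'\in\mathfrak B'.
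\]

\begin{prop}\label{count}
There is a constant $D$, independent of $N$, with the following property. For every polynomial $Q$ of degree $\leq m$ in the entries of $M$, with coefficients in $\Ci$, the function
\[
\alpha\longmapsto\sum_{(M,M')\in Y_N(\alpha)}Q(M)
\]
has degree $\leq m+D$ on $H_N$.
\end{prop}

\subsection{Linear fibres}
Write
\[
M=\begin{pmatrix}M_1\\M_2\end{pmatrix},\qquad M'=\begin{pmatrix}M'_1&M'_2\end{pmatrix},
\]
where $M_2$ has $i$ rows and $M'_2$ has $i$ columns. We group the triples $(M,M',\alpha)$, with $\alpha\in H_N$ and $(M,M')\in Y_N(\alpha)$, according to the value of $(M_1,M'_2)$. Fix one triple. Since $MM'=\alpha$, we have
\begin{equation}\label{blocks}
M_1M'_1=\alpha,\qquad M_1M'_2=0,\qquad M_2M'_2=\alpha.
\end{equation}
Consider the $F$-vector space
\[
S=\{(X,Y,\beta)\in\Mat_{r\times(r-i)}(F)\times\Mat_{i\times r}(F)\times F:\ XM_1+M'_2Y=\beta\}.
\]

\begin{lemm}\label{fibre}
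Every element of $S$ is uniquely of the form
\[
(tM'_1+M'_2Z,\ tM_2-ZM_1,\ t\alpha),\qquad t\in F,\quad Z\in\Mat_{i\times(r-i)}(F),
\]
and all these triples lie in $S$. In particular $\det\binom{M_1}{Y}=\beta^i$ on $S$.
\end{lemm}

\begin{proof}
These triples lie in $S$ because $M'M=\alpha$. After subtracting a multiple of $(M'_1,M_2,\alpha)$, it suffices to treat an element with $\beta=0$. Multiplying its equation on the right by $M'_1$ gives $X=M'_2Z$ for some $Z$. Since $M'_2$ has rank $i$, this $Z$ is unique and $Y=-ZM_1$. Finally, the determinant in question is $t^i\det M=(t\alpha)^i$.
\end{proof}

Let $S_N$ be the finite group of $(X,Y,\beta)\in S$ such that
\[
\begin{pmatrix}X&0\end{pmatrix}\in\mathfrak E\cap\pi^{-(r-i)N}\mathfrak B',\qquad
\begin{pmatrix}0\\Y\end{pmatrix}\in\mathfrak E\cap\pi^{-iN}\mathfrak B,\qquad
\beta\in\n\cap\pi^{-rN}\OO.
\]
By Lemma \ref{fibre}, the condition on the determinant is automatic once $(M_1,M'_2)$ is fixed. So the triples with the given value of $(M_1,M'_2)$ form exactly the coset $(M'_1,M_2,\alpha)+S_N$. On this affine space, $Q$ has degree $\leq m$ and the projection to $H_N$ is affine. By Lemma \ref{push}, Proposition \ref{count} follows from the estimate below.

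\subsection{A lower bound for the dimension}

\begin{lemm}\label{dim}
We have $\dim_{\Fp}S_N\geq\dim_{\Fp}H_N-D_0$, where $D_0$ depends neither on $N$ nor on the chosen triple.
\end{lemm}

\begin{proof}
We apply the Riemann--Roch theorem on the smooth projective curve with function field $F$. In this proof $v$ runs through all its places, including $\infty$. At $\infty$ we rescale: we multiply $M$ and $Y$ by $\pi^{iN}$, we multiply $M'$ and $X$ by $\pi^{(r-i)N}$, and we multiply $\alpha$ and $\beta$ by $\pi^{rN}$. All the equations above are preserved, including $\det M=\alpha^i$, and $Z$ is unchanged. With this convention, the entries of $M$ and $M'$ have valuation $\geq-c_v$ at $v$. Here the integers $c_v\geq0$ depend only on $\mathfrak E,\mathfrak B,\mathfrak B'$, and almost all of them are zero.

Let $\mathcal V$ be the vector bundle with generic fibre $S$ whose local sections are the triples with $X,Y,\beta$ integral. It has rank $i(r-i)+1$. There is an effective divisor $\mathfrak d$, depending only on $\n,\mathfrak E,\mathfrak B,\mathfrak B'$, such that $H^0(\mathcal V(-\mathfrak d))\subset S_N$. Over the constant field, $H_N$ has dimension at most $rN\deg\infty+1$. By Riemann--Roch, it is therefore enough to prove that
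\begin{equation}\label{degree}
\deg\mathcal V\geq rN\deg\infty-r^2\sum_vc_v\deg v.
\end{equation}
We compute this degree from the kernel and the image of $\beta$.

Fix $v$, with completed local ring $\OO_v$ and uniformizer $\varpi$. By \eqref{blocks}, the kernel of $M_1$ is spanned by the columns of $M'_2$. Replace $(M,M')$ by $(Mh,h^{-1}M')$ for a suitable $h\in\GL_r(\OO_v)$, and $(X,Y)$ by $(h^{-1}X,Yh)$. We may then suppose that
\[
M_1=\begin{pmatrix}B_1&0\end{pmatrix},\qquad M'_2=\begin{pmatrix}0\\B_2\end{pmatrix},
\]
with $B_1$ and $B_2$ square and invertible. Let $x_1,\dots,x_{r-i}$ and $y_1,\dots,y_i$ be the valuations of their elementary divisors. These are all $\geq-c_v$. By \eqref{blocks}, $M$ is block triangular with diagonal blocks $B_1$ and $\alpha B_2^{-1}$. As $v(\det M)=i\,v(\alpha)$, we get
\begin{equation}\label{balance}
\sum_ax_a=\sum_by_b.
\end{equation}

The kernel of $\beta$ is the lattice of those $Z$ for which $B_2Z$ and $ZB_1$ are integral. Its length relative to $\Mat_{i\times(r-i)}(\OO_v)$ is $\sum_{a,b}\min(x_a,y_b)$. Next, let $e$ be the largest of $0$, the $x_a$ and the $y_b$. The triple
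\[
\Big(\varpi^e\begin{pmatrix}B_1^{-1}\\0\end{pmatrix},\ \varpi^e\begin{pmatrix}0&B_2^{-1}\end{pmatrix},\ \varpi^e\Big)
\]
is an integral solution, so the image of $\beta$ contains $\varpi^e\OO_v$. Consequently
\[
\deg\mathcal V\geq rN\deg\infty+\sum_v\delta_v\deg v,\qquad\delta_v=\sum_{a,b}\min(x_a,y_b)-e.
\]

It remains to check that $\delta_v\geq-r^2c_v$. This is clear if $e=0$. Otherwise we may suppose, by symmetry, that $e=x_1$. The terms with $a=1$ then add up to $\sum_by_b$, which by \eqref{balance} is at least $e-(r-i-1)c_v$. Each of the other $i(r-i-1)$ terms is at least $-c_v$. This proves \eqref{degree}.
\end{proof}

\section{Proof of the main theorem}

\subsection{Proof of Theorem \ref{poly}}
The case $i=r$ is \eqref{central}. If $k<r$, then $\mathcal S_k=0$ by Proposition \ref{growth} and Theorem \ref{moments}. Suppose then that $i<r$ and $k\geq r$, and keep the notation of Section 4.

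\begin{prop}\label{coeff}
For $c\in\Har(\Gamma)$, $\sigma\in\XX$ and $P\in\Sym^mF^r$, the map $\alpha\mapsto(t_\alpha c)(\sigma)(P)$ is polynomial on $1+\n$.
\end{prop}

\begin{proof}
Write $\sigma=(\Lambda_s)$. For $\sigma'=(\Lambda'_s)\in\XX$, define two lattices in $\Mat_r(\Fi)$:
\[
\mathfrak B_{\sigma'}=\{M:\Lambda_sM\subset\Lambda'_s\text{ for all }s\},\qquad
\mathfrak B'_{\sigma'}=\{M':\Lambda'_sM'\subset\Lambda_s\text{ for all }s\}.
\]
Let $Y_{N,\sigma'}(\alpha)$ be the set of Section 5 for these lattices and for $\mathfrak E=\n\End_A(L)$.

Let $\alpha\in H_N$ and $M\in\Delta_\alpha$. Put $M'=\alpha M^{-1}$ and $j=rN+v_\infty(\alpha)\geq0$. Apply Lemma \ref{permissible} to the chain $\sigma M$, with this $j$ and with $n=(r-i)j$. Write the chains that occur in the form $\pi^{j-iN}\sigma'$. The two inclusions of the lemma become
\[
\pi^{iN}\Lambda_sM\subset\Lambda'_s,\qquad\pi^{(r-i)N}\Lambda'_sM'\subset\Lambda_s.
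\]
Since $v_\infty(\det M)=i(j-rN)$, the condition on the length becomes $\sigma'\in\XX$. Hence
\[
c(\sigma M)=\sum_{\sigma'\in\XX:\ (M,M')\in Y_{N,\sigma'}(\alpha)}c(\sigma').
\]
Now substitute the expression for $c(\sigma')$ given by Proposition \ref{trace}(i). For $\gamma\in\Gamma$, the summation condition is unchanged when $(M,M',\sigma')$ is replaced by $(M\gamma,\gamma^{-1}M',\sigma'\gamma)$. The sums over $\Delta_\alpha/\Gamma$ and over $\Gamma$ therefore combine, and we obtain
\[
(t_\alpha c)(\sigma)(P)=\sum_{\sigma'\in\XX}\ \sum_{(M,M')\in Y_{N,\sigma'}(\alpha)}c_0(\sigma')(P\circ M)\qquad(\alpha\in H_N).
\]
The outer sum runs over the finite support of $c_0$, which does not depend on $N$. Each $c_0(\sigma')(P\circ M)$ is a polynomial of degree $\leq m$ in the entries of $M$. By Proposition \ref{count}, our map has degree bounded independently of $N$ on $H_N$. As $1+\n$ is the increasing union of the $H_N$, it is polynomial.
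\end{proof}

By Proposition \ref{growth} and Theorem \ref{moments}, the linear forms $f\mapsto c_{f_g}(\sigma)(P)$ separate the points of the finite-dimensional space $\mathcal S_k$. So they span its dual. A product of polynomial maps is polynomial, and so Theorem \ref{poly} follows from \eqref{equiv} and Proposition \ref{coeff}.\qed

\subsection{The Hecke character}
Let $f$ be as in Theorem \ref{main}.

\begin{prop}\label{char}
There are ring homomorphisms $\theta_j\colon A\to\overline F$, whose images are integral over $A$, such that \eqref{hecke} holds.
\end{prop}

\begin{proof}
We fix $i$ and use induction on $r\geq i$. For $r=i$ we use \eqref{central}. Suppose that $r>i$.

\emph{First case: $f$ is a cusp form.} Choose $g$ with $f_g\neq0$. By Proposition \ref{growth} and Theorem \ref{moments}, we have $k\geq r$ and $c_{f_g}\neq0$. By \eqref{equiv}, the cocycle $c_{f_g}$ is an eigenvector of $t_\alpha$ with eigenvalue
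\[
\psi(\alpha)=\alpha^{-i}\prod_va_{v,i}^{v(\alpha)}.
\]
The map $\psi$ is multiplicative and $\psi(1)=1$. It is polynomial by Proposition \ref{coeff}, and its values are integral over $A$ by Proposition \ref{trace}(ii). Lemma \ref{mult} gives $\psi=\prod_j\theta_j$, with $\theta_j\colon A\to\overline F$.

Let $E_0$ be a finite extension of $F$ containing all $\theta_j(A)$, and let $\lambda$ be a place of $E_0$ not above $\infty$. For each $j$ there are two possibilities. If $\theta_j(A)$ is $\lambda$-integral, then the $x\in A$ with $|\theta_j(x)|_\lambda<1$ form a maximal ideal $\mathfrak p_j$. If not, then $\theta_j$ is injective and $\lambda$ pulls back to the place $\infty$, so that $|\theta_j(x)|_\lambda>1$ for all non-constant $x\in A$.

Take $\alpha\neq1$ congruent to $1$ modulo $\n$ and modulo all the $\mathfrak p_j$. It is non-constant. If the second possibility occurred, we would have $|\psi(\alpha)|_\lambda>1$, which contradicts integrality. So all $\theta_j(A)$ are integral over $A$. Adding $i$ copies of the inclusion $A\subset\overline F$ to the list gives \eqref{hecke}.

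\emph{Second case: $f$ is not a cusp form.} The function $\Phi(z',g)=\lim_{z_1\to\infty}f(z,g)$ is then non-zero. It satisfies
\[
\Phi\Big(\gamma'z',\begin{pmatrix}1&b\\0&\gamma'\end{pmatrix}g\Big)=\Phi(z',g)\qquad(\gamma'\in\GL_{r-1}(F),\ b\in F^{r-1}).
\]
Since $F$ is dense in $\Af$ and $K$ is open, this also holds for $b\in\Af^{r-1}$. By the Iwasawa decomposition, there are $x\in\Af^\times$ and $\kappa\in\prod_{v\mid\n}\GL_r(A_v)$ such that
\[
f'(z',g')=\Phi(z',\mathrm{diag}(x,g')\kappa)
\]
is non-zero. This is a weak modular form of rank $r-1$, weight $k$ and level $\n$.

As $z_1\to\infty$, the minimum $\mu(z)$ becomes equal to the minimum $\mu'(z')$ of a lattice of rank $r-1$. So Proposition \ref{growth}(i) gives $|f'(z',g')|\leq C\mu'(z')^{-k}$ for each $g'$. If $r\geq3$, then $\mu'(z')$ is likewise eventually constant as $z_2\to\infty$. Thus $f'$ is bounded at infinity, and it is a modular form.

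The cosets $hK$ that define $T_{v,i}$ correspond to the subspaces $V\subset(A/v)^r$ of codimension $i$. Choose the $h$ upper triangular. The value $\Phi(z',\mathrm{diag}(x,g')\kappa h)$ then depends only on whether $V$ contains the first basis vector, and on the image of $V$ modulo that vector. The subspaces that do not contain it fall into groups of $|A/v|^{r-i}$ with the same image. They contribute zero, because $i<r$. The others correspond bijectively to the subspaces of codimension $i$ in $(A/v)^{r-1}$. Hence $T_{v,i}f'=a_{v,i}f'$ in rank $r-1$, and the induction hypothesis applies.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
For a non-zero ideal $\mathfrak m$, let $\mathrm{Cl}_{\mathfrak m}$ be the group of fractional ideals prime to $\mathfrak m$, modulo the subgroup generated by the $\alpha A$ with $\alpha\in1+\mathfrak m$ non-zero. This group is finite. By class field theory, the Artin map identifies it with the Galois group of an abelian extension of $F$ that is unramified outside $\mathfrak m$ and in which $\infty$ splits completely.

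Let $v\nmid\n$. Some power $v^h$, with $h\geq1$, has a generator $\alpha\in1+\n$, and then
\begin{equation}\label{power}
a_{v,i}^h=\theta_1(\alpha)\cdots\theta_d(\alpha).
\end{equation}
So $a_{v,i}$ is integral over $A$, and it vanishes exactly when $v$ is the kernel of some $\theta_j$.

Extend $v\mapsto a_{v,i}$ to a completely multiplicative function $a$ on the ideals prime to $\n$. Choose finitely many ideals $\mathfrak b$ that represent $\mathrm{Cl}_\n$ and satisfy $a(\mathfrak b)\neq0$. For every $v\nmid\n$, one of the $v\mathfrak b$ has a generator in $1+\n$. By \eqref{hecke}, the finite extension $E$ of $F$ generated by the $a(\mathfrak b)$ and the $\theta_j(A)$ contains every $a_{v,i}$. This proves (i).

Let $\lambda$ be a maximal ideal of $A_E$. The ideals $\mathfrak p_j=\theta_j^{-1}(\lambda)$ are maximal, because $A_E/\lambda$ is finite. By \eqref{power}, the set $Z_\lambda$ consists of those $\mathfrak p_j$ that do not divide $\n$. For $n\geq1$ put $\mathfrak m_n=\n\prod_j\mathfrak p_j^n$. By \eqref{hecke}, the function $a$ induces a homomorphism
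\[
\mathrm{Cl}_{\mathfrak m_n}\longrightarrow(A_E/\lambda^n)^\times.
\]
The inverse limit of these homomorphisms is a character $\chi_{f,i,\lambda}$ with the properties stated in (ii). It is unique by Chebotarev's theorem.\qed

\subsection{Example}
Let $A=\Fq[t]$. A ring homomorphism $\theta\colon A\to\overline F$ acts on $\Fq$ as $x\mapsto x^{p^e}$ for some $e\geq0$. So $\theta(\alpha)=\alpha(\xi)^{p^e}$, where $\xi^{p^e}=\theta(t)$. By Theorem \ref{main}, a simultaneous eigenform $f$ of rank $r$ therefore has monic polynomials $H_{f,1},\dots,H_{f,r}\in\overline F[X]$, with coefficients integral over $A$, such that
\[
T_{\alpha,i}f=\Big(\prod_{H_{f,i}(\xi)=0}\alpha(\xi)\Big)f\qquad(\alpha\in1+\n).
\]
Here the roots are counted with multiplicity. In other words, the eigenvalue is the resultant of $H_{f,i}$ and $\alpha$. We can always take $H_{f,r}=(X-t)^k$. For the discriminant form in rank two, the known eigenvalues \cite{Go} correspond to $H_{f,1}=(X-t)^{q-1}$.

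Suppose now that $f$ is a cusp form of the lowest possible weight $k=r$. Then $m=0$, and both $\Har(\Gamma)$ and the operators $t_\alpha$ are defined over $\Fp$. We can thus apply Lemma \ref{mult} with $R=\overline{\mathbb F}_p$, and take
\[
H_{f,i}=(X-t)^i\,h_{f,i}(X),\qquad h_{f,i}\in\overline{\mathbb F}_p[X].
\]
For $v\nmid\n$, the eigenvalue $a_{v,i}$ vanishes exactly when a generator of $v$ has a root in common with $h_{f,i}$. When $r=2$ and $f$ comes from an elliptic curve over $F$ with split multiplicative reduction at $\infty$ \cite{GR}, the primes with $a_{v,1}=0$ are the primes of supersingular reduction. In every rank, the polynomials $h_{f,1},\dots,h_{f,r-1}$ thus play the role of the Hasse invariant.

\end{document}
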